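\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\title[Prescribed Jacobians by heat kernel]
{Prescribed Jacobians by heat kernel, random shears, and the distortion of separated nets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve the prescribed Jacobian equation for a measurable density bounded away from zero and infinity
by means of an anisotropic heat kernel, and prove that the solution and its inverse are Lipschitz up to a power of the logarithm.
It follows that every separated net in $\R^d$ is equivalent to $\Z^d$ with polylogarithmic distortion.
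We also map any $n^d$ lattice points onto the grid $\{1,\dots,n\}^d$ with Lipschitz constant $O((\log n)^{3/d})$.
\end{abstract}

\maketitle

\section{Introduction}

Moser \cite{Mo} and Dacorogna and Moser \cite{DM} showed that a sufficiently regular positive function $\rho$
with the correct integral is the Jacobian determinant of a diffeomorphism. For a measurable $\rho$, one looks for a homeomorphism $F$ such that
\begin{equation}\label{jac}
|F(E)|=\int_E \rho(z)\,dz
\end{equation}
for all Borel sets $E$. Here, $|\cdot|$ is the Lebesgue measure, and we call $\rho$ a {\it density with bound $K$} if
$K^{-1}\leq\rho\leq K$. In every dimension $d\geq2$, Burago and Kleiner \cite{BK} and McMullen \cite{Mc} found such densities for which
\eqref{jac} has no bi-Lipschitz solution. They deduced that some separated net is not bi-Lipschitz equivalent to $\Z^d$.
A set $X\subset\R^d$ is a {\it separated net} if the distances between its points are bounded below and $\dist(\cdot,X)$ is bounded above.

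In the positive direction, Rivi\`ere and Ye \cite{RY} and McMullen \cite{Mc} constructed bi-H\"older solutions by repeated subdivision of cubes.
Each subdivision may multiply the distortion by a constant, and the resulting exponent depends on $K$.
Exponents arbitrarily close to $1$ are obtained in \cite{RY} when $\rho$ is continuous. The known obstructions are much weaker than a loss in the exponent. Set
$$
\omega_\alpha(r)=r\bigl(\log(e+1/r)\bigr)^\alpha.
$$
Dymond and Kalu\v za \cite{DK} proved that there are $\alpha=\alpha(d)>0$ and a separated net having no bijection $f$ onto $\Z^d$
for which both $f$ and $f^{-1}$ satisfy
\begin{equation}\label{hom}
|f(p)-f(q)|\leq CR\,\omega_\alpha(|p-q|/R)\qquad (R>0,\ |p|,|q|\leq R).
\end{equation}
By \cite{Mc}, such a bijection always exists if $\omega_\alpha(r)$ is replaced with some power of $r$.
The problem is to decide whether the true loss is a power or a logarithm.
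As far as we know, it has been open even whether every H\"older exponent less than $1$ can be attained.

A related question of Feige concerns the least $L_d(n)$ such that every set of $n^d$ points of $\Z^d$ has an
$L_d(n)$-Lipschitz bijection onto $\{1,\dots,n\}^d$. Dymond, Kalu\v za and Kopeck\'a \cite{DKK} proved that $L_d(n)$ is unbounded.
Trivially $L_d(n)\leq\sqrt d\,n$, and we know of no earlier upper bound smaller than a power of $n$.

Our starting point is the heat kernel variant of the Beurling--Ahlfors extension, due to Fefferman, Kenig and Pipher \cite{FKP} and developed by Wei and Matsuzaki \cite{WM}.
If $u(x,t)$ is the heat extension of a weight on $\R$, then the first component $U$ of this extension satisfies
$U_x=u(x,t^2)$ and $U_t=\frac t2u_x(x,t^2)$. Thus $U(\cdot,t)$ solves \eqref{jac} for the smoothed weight, and its level curves follow the heat flux.
Everything is controlled by the first two derivatives of $u$. In \cite{WM}, a bound for the first derivative is passed to the second by factoring the kernel,
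and the estimates are localized by the Gaussian decay. We use the same scheme in $\R^d$.
Transport along the heat flux in higher dimensions also appears in \cite{ASV} and \cite{KM}. Applied directly to a bounded density,
it again allows the loss of a constant factor at every scale.

In this paper, we remove this loss by two modifications. The heat is made to diffuse faster in the vertical direction than in the horizontal ones,
and the density is first composed with a random Lipschitz shear. After the shear, all horizontal derivatives of the heat extension are small.
Only one diagonal entry of the velocity gradient is then left to cause exponential growth, and that entry is controlled by conservation of mass.
The idea that averaging along a random path improves regularity is borrowed from the theory of regularization by noise; see Davie \cite{Da} and Catellier and Gubinelli \cite{CG}.

Section 2 contains the estimates for the flow, and Section 3 constructs the shear.
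As a result, we solve \eqref{jac} on the torus by a homeomorphism which, together with its inverse, has the modulus of continuity
$$
C\omega_\beta(r)\quad\text{for any prescribed }\beta>4
$$
(Theorem \ref{torus}). The exponent depends on neither $K$ nor $d$. In Section 4, we obtain logarithmic moduli for
the problem with identity boundary values (Theorem \ref{dirichlet}) and for the problem on $\R^d$ (Theorem \ref{global}).
In Section 5, we prove that every separated net has a bijection onto $\Z^d$ satisfying \eqref{hom} in both directions for any $\alpha>16$
(Theorem \ref{nets}), and that $L_d(n)\leq C(\log n)^{3/d}$ (Theorem \ref{feige}).
Together with \cite{DK}, this settles the above problem: the loss is a power of the logarithm.

\section{Heat equation with two scales}

In this section, we associate a homeomorphism with a density whose heat extension varies slowly in the horizontal directions.

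We write $F_*\rho=\rho'$ if $\int_{F(E)}\rho'=\int_E\rho$ for all Borel sets $E$, so that \eqref{jac} reads $F_*\rho=1$.
A homeomorphism $F$ is {\it $\alpha$-regular with constant $C$} if $F$ and $F^{-1}$ have the modulus of continuity $C\omega_\alpha$.
We have $r\leq\omega_\alpha(r)\leq C_\alpha\omega_\alpha(r')$ for $r\leq r'$. Hence, the composition of an $\alpha$-regular map and
an $\alpha'$-regular map is $(\alpha+\alpha')$-regular. Bi-Lipschitz maps are $0$-regular.

Throughout the paper, $d\geq2$, and we fix
$$
\beta=4+4\theta,\qquad \theta>0.
$$
Positive constants $C,c$ depend only on $d$, $K$, and $\beta$ unless other data are indicated.
Points of $\T^d=\R^d/\Z^d$ are written as $z=(x,y)$ with $x\in\T^{d-1}$ and $y\in\T$, and functions on $\T^d$ are regarded as periodic functions on $\R^d$.

Let $\gamma_\lambda$ be the centered Gaussian density with covariance $\lambda^2I$, and let $P_{\lambda,\ell}$ be the convolution with
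$\gamma_\lambda(x)\gamma_\ell(y)$. Then
\begin{equation}\label{gauss}
\Vert\partial_x^a\partial_y^bP_{\lambda,\ell}f\Vert_\infty\leq C_{a,b}\lambda^{-|a|}\ell^{-b}\Vert f\Vert_\infty.
\end{equation}
For $s\geq2\beta$, we set
$$
\lambda=\lambda(s)=e^{-s},\qquad \ell=\ell(s)=s^\beta e^{-s},\qquad \delta=\delta(s)=s^{-1-\theta},\qquad P_s=P_{\lambda(s),\ell(s)}.
$$
We note that $\delta$ is integrable and that $\kappa=-\ell'/\ell=1-\beta/s$ lies in $[1/2,1]$.
The heat equation takes the form
\begin{equation}\label{heat}
\partial_sP_sf+\dv J_sf=0,\qquad J_sf=(\lambda^2\nabla_xP_sf,\ \kappa\ell^2\partial_yP_sf).
\end{equation}
Let $s_0\geq2\beta$ be an integer with $\ell(s_0)\leq1$. We say that $f$ is {\it balanced from $s_0$} if
\begin{equation}\label{balanced}
\lambda(j)\Vert\nabla_xP_jf\Vert_\infty\leq\delta(j)\quad\text{for all integers }j\geq s_0.
\end{equation}

A smooth function $u$ and a smooth vector field $J$ on $\T^d\times[s_0,\infty)$ form an {\it admissible pair with constant $A$} if
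$\partial_su+\dv J=0$, $A^{-1}\leq u\leq A$, and the velocity $v=J/u=(v^x,v^y)\in\R^{d-1}\times\R$ satisfies
\begin{equation}\label{adm}
|v|\leq A\ell,\quad |\nabla_xv^x|\leq A\delta,\quad |\partial_yv^x|\leq A\delta s^{-\beta},\quad |\nabla_xv^y|\leq A\delta s^\beta.
\end{equation}
Nothing is required of $\partial_yv^y$.

\begin{lemma}\label{pair}
If a density $\sigma$ with bound $K$ is balanced from $s_0$, then $(P_s\sigma,J_s\sigma)$ is admissible with a constant depending only on $d$, $K$, and $\beta$.
\end{lemma}

\begin{proof}
Let $u=P_s\sigma$, so that $K^{-1}\leq u\leq K$. Take the integer $j\in[s+1,s+2)$. We factor the kernel as
$P_s=P_{\tilde\lambda,\tilde\ell}P_j$, where
$$
\tilde\lambda^2=\lambda(s)^2-\lambda(j)^2\geq\lambda(s)^2/2,\qquad \tilde\ell^2=\ell(s)^2-\ell(j)^2\geq\ell(s)^2/2.
$$
Putting one horizontal derivative on $P_j\sigma$ and the other derivatives on the first factor, we obtain from \eqref{gauss} and \eqref{balanced} that
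$$
|\nabla_xu|\leq\frac{C\delta}{\lambda},\qquad |\nabla_x^2u|\leq\frac{C\delta}{\lambda^2},\qquad |\partial_y\nabla_xu|\leq\frac{C\delta}{\lambda\ell}.
$$
Moreover, $|\partial_yu|\leq C/\ell$ by \eqref{gauss}. Since $v^x=\lambda^2\nabla_xu/u$, $v^y=\kappa\ell^2\partial_yu/u$, and $\ell/\lambda=s^\beta$,
differentiation gives \eqref{adm}.
\end{proof}

\begin{proposition}\label{flow}
Let $(u,J)$ be admissible with constant $A$, and assume that $u(\cdot,s)\to\sigma$ in $L^1$ as $s\to\infty$.
Let $Z_s$ be the flow of $v$ with $Z_{s_0}={\rm id}$. Then $Z_s$ converges to a homeomorphism $Z$ of $\T^d$ such that
$Z_*u(\cdot,s_0)=\sigma$ and
\begin{equation}\label{tail}
\dist(Z_s(z),Z(z))\leq2A\ell(s).
\end{equation}
Moreover, $Z$ is $\beta$-regular with a constant depending only on $d$, $\beta$, $A$, and $s_0$.
\end{proposition}

\begin{proof}
The constants in this proof may depend on $A$ and $s_0$. A dot denotes the derivative in $s$ along a trajectory.
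The continuity equation gives $\dot u=-u\dv v$. Hence,
\begin{equation}\label{det}
u(Z_s(z),s)\det DZ_s(z)=u(z,s_0),
\end{equation}
and $\det DZ_s\geq A^{-2}$.

For a unit vector $e$, we write $DZ_s(z)e=(p,q)\in\R^{d-1}\times\R$ and set $\tilde q=uq$. The variational equation is
$$
\dot p=(\nabla_xv^x)p+(\partial_yv^x)q,\qquad \dot q=\nabla_xv^y\cdot p+(\partial_yv^y)q.
$$
The term $\partial_yv^y$ cancels in the equation for $\tilde q$:
$$
\dot{\tilde q}=u\nabla_xv^y\cdot p-(\dv_xv^x)\tilde q.
$$
Let $m(s)=|p|+s^{-\beta}|\tilde q|$. As $s^{-\beta}$ decreases, \eqref{adm} implies $\dot m\leq C\delta m$ almost everywhere.
Since $\delta$ is integrable, $m(s)\leq C$ for all $s$. Thus, the first $d-1$ rows of $DZ_s$ are bounded by $C$, and the last row by $Cs^\beta$.
Every cofactor involves the last row at most once, so that $\Vert(DZ_s)^{-1}\Vert\leq Cs^\beta$.
Therefore, $Z_s$ is $Cs^\beta$-bi-Lipschitz.

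By $|v|\leq A\ell\leq-2A\ell'$, the maps $Z_s$ converge uniformly to a continuous surjection $Z$ satisfying \eqref{tail}.
Let $r=\dist(z,z')$ and $r'=\dist(Z(z),Z(z'))$. For every $s\geq s_0$, we have
$$
r'\leq Cs^\beta r+4A\ell(s),\qquad r\leq Cs^\beta(r'+4A\ell(s)).
$$
Letting $s\to\infty$ in the second inequality, we see that $Z$ is injective. If $0<r\leq e^{-s_0}$, the choice $s=\log(1/r)$ in the first one gives $r'\leq C\omega_\beta(r)$.
If $0<r'\leq e^{-s_0}$, the choice $s=2\log(1/r')$ in the second one gives $r\leq C\omega_\beta(r')$.
For larger distances these bounds are trivial. Finally, \eqref{det} yields
$\int(\varphi\circ Z_s)\,u(\cdot,s_0)=\int\varphi\,u(\cdot,s)$ for every continuous $\varphi$, and the limit of this identity is $Z_*u(\cdot,s_0)=\sigma$.
\end{proof}

\medskip
\section{Random shears and the Jacobian equation on the torus}

We show that any bounded function becomes balanced after a change of variables of the form
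$$
S(x,y)=(x+w(y),y),
$$
where $w:\T\to\R^{d-1}$ is Lipschitz. Such a shear is bi-Lipschitz and preserves the Lebesgue measure.
We use the Azuma--Hoeffding inequality \cite{Az}: if a martingale with differences bounded by constants $c_i$ converges to $X$ and starts from $\mathbb EX$, then
$\mathbb P(|X-\mathbb EX|>t)\leq2\exp(-t^2/(2\sum c_i^2))$.

\begin{proposition}\label{shear}
For every $\eta>0$, there is an integer $s_0=s_0(d,K,\beta,\eta)$ with the following property.
Given two Borel functions $f_0,f_1$ on $\T^d$ with $|f_i|\leq K$, there is a $C$-Lipschitz map $w$ with $|w|\leq\eta$ such that
$f_0\circ S$ and $f_1\circ S$ are balanced from $s_0$.
\end{proposition}

\begin{proof}
For $k\geq2$ and $0\leq i<2^k$, we set
$$
\alpha_k=2^{-k}k^{-1-\theta},\qquad \tau_{k,i}(y)=\max\{0,\,1-2^k\dist(y,i2^{-k})\}\quad(y\in\T).
$$
At each $y$, at most two of the functions $\tau_{k,i}$ of level $k$ are nonzero, and their sum is $1$.
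Let $\xi_{k,i}$ be independent and uniformly distributed on $[-1,1]^{d-1}$, and define
$$
w(y)=\sum_{k\geq k_0}\alpha_k\sum_i\tau_{k,i}(y)\xi_{k,i}.
$$
For every outcome, $w$ is $C$-Lipschitz because $\sum2^k\alpha_k<\infty$. We fix $k_0$ so large that $|w|\leq\eta$.

Let $f$ be one of $f_0,f_1$. We fix a large integer $j$, a point $z_0=(x_0,y_0)$, and a horizontal partial derivative $\partial$.
The quantities $\lambda,\ell,\delta$ are evaluated at $s=j$. Let $g(\cdot,y)=\lambda\partial(\gamma_\lambda\ast f(\cdot,y))$, with the convolution taken in $x$ only.
Since this convolution commutes with the shear,
$$
X:=\lambda\,\partial P_j(f\circ S)(z_0)=\int_\R g(x_0+w(y),y)\gamma_\ell(y_0-y)\,dy.
$$

We need two estimates for the integrand. The first is $|\nabla_xg|\leq C/\lambda$. For the second,
note that $g$ is the $\partial$-derivative of a function bounded by $K\lambda$. Hence,
$|\mathbb Eg(x+\alpha\xi,y)|\leq K\lambda/\alpha$ if $\xi$ is uniform on $[-1,1]^{d-1}$ and $\alpha>0$.
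At each $y$, some $\tau_{k,i}(y)$ is at least $1/2$. Denoting by $\mathbb E_k$ the expectation in the variables of level $k$ alone, we thus have
\begin{equation}\label{mean}
|\mathbb E_kg(x_0+w(y),y)|\leq2K\lambda/\alpha_k.
\end{equation}
In particular, $|\mathbb EX|\leq2K\lambda/\alpha_{k_0}\leq\delta/(4d)$ when $j$ is large.

We reveal the variables $\xi_{k,i}$ in the lexicographic order of $(k,i)$, and consider the martingale of the conditional expectations of $X$.
A change of $\xi_{k,i}$ affects $w(y)$ only where $\tau_{k,i}(y)>0$, and there by at most $C\alpha_k$.
It therefore changes $g(x_0+w(y),y)$ by at most $C\alpha_k/\lambda$.
On the other hand, the variables of level $k+1$ are still averaged at this step, so that \eqref{mean} bounds the conditional expectation of
$g(x_0+w(y),y)$ by $C\lambda/\alpha_k$. Consequently, the martingale difference of index $(k,i)$ is bounded by $Cb_kp_{k,i}$, where
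$$
b_k=\min\Bigl\{\frac{\alpha_k}{\lambda},\frac{\lambda}{\alpha_k}\Bigr\},\qquad
p_{k,i}=\int_{\{y\in\R:\,\tau_{k,i}(y)>0\}}\gamma_\ell(y_0-y)\,dy.
$$

Here, $\sum_ip_{k,i}\leq2$, and $p_{k,i}\leq C2^{-k}/\ell$ because the periodization of $\gamma_\ell$ is bounded by $C/\ell$.
Using $2^{-k}=\alpha_kk^{1+\theta}$ and $b_k\alpha_k\leq\lambda$, we obtain
$$
\sum_{k,i}b_k^2p_{k,i}^2\leq\frac C\ell\sum_kb_k^2\alpha_kk^{1+\theta}\leq Cj^{-\beta}\sum_kb_kk^{1+\theta}.
$$
Since $\alpha_{k+1}\leq\alpha_k/2$, we have $\sum_kb_k\leq4$. The terms with $k\leq2j$ in the last sum thus contribute at most $Cj^{1+\theta}$,
and the others at most $\sum_{k>2j}2^{-k}e^j\leq1$. The Azuma--Hoeffding inequality now gives
$$
\mathbb P\Bigl(|X|>\frac{\delta}{2d}\Bigr)\leq2\exp(-c\delta^2j^{\beta-1-\theta})=2\exp(-cj^{1+\theta}).
$$

We apply this to both functions, to all horizontal derivatives, and to all $z_0$ in a $\lambda^2$-dense subset of $\T^d$ with at most $Ce^{2dj}$ points.
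By \eqref{gauss}, the function $\lambda\nabla_xP_j(f\circ S)$ is $C/\lambda$-Lipschitz, and $C\lambda\leq\delta/2$ for large $j$.
Hence, the inequality in \eqref{balanced} holds for this $j$ and for both functions outside an event of probability at most $C\exp(2dj-cj^{1+\theta})$.
The sum of these probabilities over $j\geq s_0$ is less than $1$ if $s_0$ is sufficiently large.
\end{proof}

We may increase $s_0$ without affecting the conclusion. The scales coarser than $s_0$ are handled by the following form of the theorem of Moser \cite{Mo}.

\begin{lemma}\label{moser}
Let $U\subset\T^d$ be connected and open, and let $E\subset U$ be compact.
Suppose that $u_0,u_1$ are smooth, $A^{-1}\leq u_i\leq A$, $|\nabla u_i|\leq A$, and that $u_1-u_0$ is supported in $E$ and has integral zero.
Then there is a diffeomorphism $M$ of $\T^d$, equal to the identity outside $U$, such that $M_*u_0=u_1$. Its bi-Lipschitz constant depends only on $U$, $E$, and $A$.
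\end{lemma}

\begin{proof}
Cover $E$ by finitely many open cubes in $U$ with connected union. By a partition of unity and by transferring integrals along chains of overlapping cubes,
we write $u_1-u_0$ as a sum of functions of integral zero, each compactly supported in one cube.
Successive integration in the coordinates represents each of them as the divergence of a smooth field compactly supported in that cube.
This gives a field $V$ compactly supported in $U$ with $\dv V=u_1-u_0$ and $\Vert V\Vert_{C^1}\leq C(U,E,A)$.
The time-one map of $-V/((1-t)u_0+tu_1)$ has the required properties.
\end{proof}

\begin{theorem}\label{torus}
Let $\beta>4$. For every density $\rho$ on $\T^d$ with bound $K$ and integral $1$, there is a homeomorphism $F$ of $\T^d$ satisfying \eqref{jac}
that is $\beta$-regular with a constant depending only on $d$, $K$, and $\beta$. In particular, $F$ and $F^{-1}$ are H\"older continuous with every exponent less than $1$.
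\end{theorem}

\begin{proof}
By Proposition \ref{shear} with $\eta=1$, there is a shear $S$ for which $\sigma=\rho\circ S$ is balanced from $s_0$. We have $S_*\sigma=\rho$.
Lemma \ref{pair} and Proposition \ref{flow} give a $\beta$-regular $Z$ with $Z_*(P_{s_0}\sigma)=\sigma$.
By \eqref{gauss} and Lemma \ref{moser} for $U=E=\T^d$, there is a $C$-bi-Lipschitz $M$ with $M_*(P_{s_0}\sigma)=1$.
Then $F=M\circ Z^{-1}\circ S^{-1}$ is the desired map.
\end{proof}

\medskip
\section{Localization and the Jacobian equation with boundary values}

The heat kernel does not have compact support, but its decay allows us to make two flows coincide away from the set where their densities differ.

\begin{proposition}\label{local}
Let $U\subset\R^d$ be bounded, connected and open, and let $E\subset U$ be compact.
Let $\rho_0,\rho_1$ be densities on $U$ with bound $K$ that have the same integral and agree outside $E$.
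Then there is a homeomorphism $F$ of $\R^d$, equal to the identity outside $U$, such that $F_*\rho_0=\rho_1$ on $U$.
It is $2\beta$-regular with a constant depending only on $U$, $E$, $K$, and $\beta$.
\end{proposition}

\begin{proof}
The constants may now depend on $U$ and $E$. After a similarity, we assume $\overline U\subset(1/3,2/3)^d$, regard $U$ as a subset of $\T^d$, and extend both densities by $1$.
We choose a connected open set $U'\supset E$ and $\eta>0$ such that the closed $2\eta$-neighborhood of $U'$ lies in $U$ and the closed $3\eta$-neighborhood $E'$ of $E$ lies in $U'$.
Let $\chi$ be a smooth function supported in $E'$ with $\chi=1$ on the $2\eta$-neighborhood of $E$.

Proposition \ref{shear} gives a shear $S$ with $|w|\leq\eta$ such that $\sigma_i=\rho_i\circ S$ $(i=0,1)$ are balanced from $s_0$.
The difference $h=\sigma_1-\sigma_0$ vanishes outside the closed $\eta$-neighborhood of $E$. We set
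\begin{align*}
u_0&=P_s\sigma_0, & J^0&=J_s\sigma_0,\\
u_1&=u_0+\chi P_sh+\nabla\chi\cdot\int_s^\infty J_th\,dt, & J^1&=J^0+\chi J_sh.
\end{align*}
By \eqref{heat}, $\partial_su_1+\dv J^1=0$. The pair $(u_0,J^0)$ is admissible by Lemma \ref{pair}, with a constant $A$ independent of $s_0$.

We verify that $(u_1,J^1)$ is also admissible. Where $\dist(z,E)<2\eta$, it equals $(P_s\sigma_1,J_s\sigma_1)$, and Lemma \ref{pair} applies.
Every other point is at distance at least $\eta$ from the support of $h$. There, the decay of the Gaussian gives
$$
|\partial^aP_sh|\leq C_a\lambda^{-|a|}\exp(-\eta^2/(4\ell^2))\leq C_a'\lambda^3
$$
for every multi-index $a$. Thus, $u_1$ is smooth, and $u_1-u_0$, $J^1-J^0$ and their first spatial derivatives are $O(\lambda^3)$ at these points.
We take $s_0$ so large that $(2K)^{-1}\leq u_1\leq2K$ and $2A\ell(s_0)<\eta$.
As $|J^0|\leq C$ and $|\nabla u_0|+|DJ^0|\leq C/\lambda$, the two velocities and their first spatial derivatives differ by $O(\lambda^2)$ at these points.
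Since $\lambda^2\leq C\delta s^{-\beta}$ and $\lambda^2\leq\ell$, we obtain \eqref{adm} for $(u_1,J^1)$.

As $s\to\infty$, we have $u_1\to\sigma_0+\chi h=\sigma_1$ in $L^1$. Proposition \ref{flow} gives $\beta$-regular maps $Z^0,Z^1$ with
$Z^i_*u_i(\cdot,s_0)=\sigma_i$. In particular, $u_0(\cdot,s_0)$ and $u_1(\cdot,s_0)$ have the same integral. They agree outside $E'$, so that
Lemma \ref{moser} gives a $C$-bi-Lipschitz $M$, equal to the identity outside $U'$, with $M_*u_0(\cdot,s_0)=u_1(\cdot,s_0)$. We define
$$
G=Z^1\circ M\circ(Z^0)^{-1},\qquad F=S\circ G\circ S^{-1}.
$$
Then $F$ is $2\beta$-regular and $F_*\rho_0=\rho_1$.

Suppose that $\dist(z,U')>\eta$. By \eqref{tail}, the trajectory of the first flow ending at $z$ avoids $U'$.
Hence, $M$ fixes its initial point, and it is also a trajectory of the second flow. This shows $G(z)=z$, and therefore $F$ is the identity outside $U$.
We extend $F|_U$ to $\R^d$ by the identity. The two metrics agree on $\overline U$, and a segment from a point of $U$ to a point outside $U$ meets $\partial U$.
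Thus, the extension is $2\beta$-regular.
\end{proof}

If $U$ and $E$ are dilated by a factor $R$, the modulus of continuity becomes
\begin{equation}\label{scaled}
CR\,\omega_{2\beta}(r/R)=Cr\bigl(\log(e+R/r)\bigr)^{2\beta}
\end{equation}
with the same $C$. Maps supported in disjoint sets can be combined without changing the exponent. Indeed, let $F_i$ be homeomorphisms equal to the identity outside disjoint
open sets $U_i$, and let $F=F_i$ on $U_i$ and $F={\rm id}$ elsewhere. For $z\in U_i$ and $z'\in U_k$ with $i\neq k$, we have
\begin{equation}\label{glue}
F(z)-F(z')=(F_i(z)-F_i(z'))+(F_k(z)-F_k(z'))-(z-z').
\end{equation}
For all other pairs, $F$ agrees with a single $F_i$ at both points. The same applies to $F^{-1}$.

\begin{theorem}\label{dirichlet}
There is an exponent $\alpha=\alpha(d)$ with the following property. Let $\Omega\subset\R^d$ be bi-Lipschitz equivalent to the closed unit ball, for instance a closed cube.
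For every density $\rho$ on $\Omega$ with bound $K$ and integral $|\Omega|$, there is a homeomorphism $F$ of $\Omega$ that satisfies \eqref{jac}, fixes $\partial\Omega$ pointwise,
and is $\alpha$-regular with a constant depending only on $\Omega$ and $K$.
\end{theorem}

\begin{proof}
We take $\beta=5$, and first assume that $\Omega$ is the ball. Choose a Whitney cover of its interior by open balls $B_i\subset\Omega$
whose radii $r_i$ are comparable to their distances from $\partial\Omega$. Let $\varphi_i\geq0$ be a smooth partition of unity such that $\varphi_i\not\equiv0$,
$|\nabla\varphi_i|\leq C/r_i$, and $\varphi_i$ is supported in the closed concentric ball of radius $r_i/2$.
The balls can be divided into $m=m(d)$ classes, each consisting of disjoint balls. We set $c_i=\int\varphi_i\rho/\int\varphi_i$ and
$$
\rho_\nu=\rho+\sum_{i\text{ of class}\,\leq\nu}\varphi_i(c_i-\rho)\qquad(0\leq\nu\leq m).
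$$
These are densities with bound $K$, being pointwise convex combinations of $\rho$ and the $c_i$.
We apply Proposition \ref{local} to $\rho_{\nu-1}$ and $\rho_\nu$ in each ball of class $\nu$.
By \eqref{scaled} and \eqref{glue}, we obtain a $2\beta$-regular map fixing $\partial\Omega$ that carries $\rho_{\nu-1}$ to $\rho_\nu$.
The last density $\rho_m=\sum c_i\varphi_i$ satisfies $|\nabla\rho_m(z)|\leq C/(1-|z|)$.

Next, we make the density equal to $1$ near the boundary. Write $z=t^{1/d}\zeta$ with $|\zeta|=1$, so that the Lebesgue measure is a constant multiple of $dt\,d\zeta$.
Let $t_1=1-1/(4K)$. We define $g_\zeta(t)=t$ on $[0,1/2]$ and
$$
g_\zeta(t)=1-\int_t^1\rho_m(\tau^{1/d}\zeta)\,d\tau\qquad(t_1\leq t\leq1),
$$
and interpolate affinely on $[1/2,t_1]$. Since $3/4\leq g_\zeta(t_1)\leq1-1/(4K^2)$, the slopes of $g_\zeta$ lie between $(2K)^{-1}$ and $2K$. Moreover,
$$
\Vert g_\zeta-g_{\zeta'}\Vert_\infty\leq C\int_0^1\min\Bigl\{1,\frac{|\zeta-\zeta'|}{1-\tau}\Bigr\}\,d\tau\leq C\omega_1(|\zeta-\zeta'|).
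$$
Hence, $G(t^{1/d}\zeta)=g_\zeta(t)^{1/d}\zeta$ is $1$-regular and fixes $\partial\Omega$.
The density $G_*\rho_m$ has bound $2K^2$ and equals $1$ for $|z|^d\geq1-1/(4K^2)$.
One more application of Proposition \ref{local} carries it to $1$. The composition of all these maps is $(2\beta(m+1)+1)$-regular.

In general, let $\Theta$ be a bi-Lipschitz map of $\Omega$ onto the ball. The densities $\Theta_*\rho$ and $\Theta_*1$ have the same mean.
After dividing them by this mean, we obtain solutions $F_0$ and $F_1$ on the ball. Then $F=\Theta^{-1}\circ F_1^{-1}\circ F_0\circ\Theta$ is a solution with twice the exponent.
\end{proof}

\begin{theorem}\label{global}
Let $\alpha>16$. For every density $\rho$ on $\R^d$ with bound $K$, there is a homeomorphism $F$ of $\R^d$ satisfying \eqref{jac} such that
$F$ and $F^{-1}$ satisfy \eqref{hom} with a constant depending only on $d$, $K$, and $\alpha$.
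\end{theorem}

\begin{proof}
We take $\beta=\alpha/4$. Let $U_k=\{4^k<|z|<4^{k+2}\}$ for $k\in\Z$. These sets are connected, and those with indices of the same parity are disjoint.
Choose a radial continuous function $\varphi\geq0$ compactly supported in $U_0$ such that $\varphi_k(z)=\varphi(4^{-k}z)$ form a partition of unity on $\R^d\setminus\{0\}$.
With $c_k=\int\varphi_k\rho/\int\varphi_k$, we set
$$
\rho_1=\rho+\sum_{k\text{ even}}\varphi_k(c_k-\rho),\qquad \rho_2=\sum_kc_k\varphi_k.
$$
Applying Proposition \ref{local} in the even annuli and then in the odd ones, we obtain $F_1$ and $F_2$ with $(F_1)_*\rho=\rho_1$ and $(F_2)_*\rho_1=\rho_2$.
They change $|z|$ by a factor of at most $16$. An annulus $U_k$ meets $\{|z|\leq R\}$ only if $4^k<R$. Hence, by \eqref{scaled} and \eqref{glue},
these maps and their inverses satisfy \eqref{hom} with exponent $2\beta$.

The density $\rho_2$ is radial and has bound $K$. The map
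$$
G(z)=\Bigl(d\int_0^{|z|}\rho_2(r)r^{d-1}dr\Bigr)^{1/d}\frac z{|z|},\qquad G(0)=0,
$$
is therefore $C$-bi-Lipschitz with $G_*\rho_2=1$. We set $F=G\circ F_2\circ F_1$.
\end{proof}

\medskip
\section{The distortion of separated nets and of finite lattice sets}

We pass from densities to discrete sets by the marriage theorem, following \cite{BK} and \cite{Mc}. The form we need is as follows.
If a nonnegative matrix with countable index sets has finitely many nonzero entries in each row and column, and all row and column sums are $1$,
then there is a bijection between rows and columns that selects only positive entries.

\begin{theorem}\label{nets}
Let $\alpha>16$. For every separated net $X\subset\R^d$, there is a bijection $f:X\to\Z^d$ such that $f$ and $f^{-1}$ satisfy \eqref{hom}.
In particular, their Lipschitz constants in the ball of radius $R\geq2$ about the origin are $O((\log R)^\alpha)$.
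\end{theorem}

\begin{proof}
The constants depend on $X$ and $\alpha$. The Voronoi cells $V_p$ $(p\in X)$ have bounded diameters and contain balls of a fixed radius.
Thus, the function $\rho$ equal to $1/|V_p|$ on $V_p$ is a density with some bound $K$. Let $F$ be given by Theorem \ref{global}.
The sets $F(V_p)$ are bounded, have measure $1$, and partition $\R^d$ up to a null set.
The marriage theorem for the matrix $|F(V_p)\cap(q+[0,1]^d)|$ gives a bijection $f:X\to\Z^d$ and points $z_p\in V_p$ with $F(z_p)\in f(p)+[0,1]^d$.

Let $p,p'\in X$ be distinct with $|p|,|p'|\leq R$. Since $X$ is separated, $R\geq c$ and $|p-p'|\geq c$. Hence, $|z_p|,|z_{p'}|\leq CR$ and $|z_p-z_{p'}|\leq C|p-p'|$, so that
$$
|f(p)-f(p')|\leq|F(z_p)-F(z_{p'})|+2\sqrt d\leq CR\,\omega_\alpha(|p-p'|/R).
$$
The same argument with $F^{-1}$ gives the estimate for $f^{-1}$.
\end{proof}

In the question of Feige, the set may have large holes, so that the corresponding density has no lower bound.
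On the other hand, only an upper Lipschitz bound is required. This allows us to replace the shear with a random map that wraps the set around the torus many times.
We use Bernstein's inequality in the following form: if $Y$ is a sum of independent variables with values in $[0,b]$ and $\mathbb EY\leq1$, then
$\mathbb P(|Y-\mathbb EY|>t)\leq2\exp(-t^2/(3b))$ for $0<t\leq1$.

\begin{theorem}\label{feige}
For every $n\geq2$ and every set $X\subset\Z^d$ of $n^d$ points, there is a bijection $f:X\to\{1,\dots,n\}^d$ with Lipschitz constant at most $C(\log n)^{3/d}$,
where $C$ depends only on $d$.
\end{theorem}

\begin{proof}
All constants depend only on $d$. For a large constant $C_0$ chosen below, we set
$$
\Lambda=(C_0\log^3n)^{1/d}\geq1,\qquad B=n/\Lambda,\qquad \varepsilon=1/(4\log n)<1/2.
$$
If $B<1$, any bijection is $\sqrt d\,\Lambda$-Lipschitz. We therefore assume $B\geq1$.

First, we spread $X$ almost uniformly over $\T^d$. Let $\vartheta$ be a Lipschitz function equal to $1$ on $[0,1]^d$ and to $0$ outside $(-1,2)^d$.
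Let $\xi_i$ $(i\in\Z^d)$ be independent and uniform on $[0,1]^d$. For every outcome, $W(z)=\sum_i\vartheta(z-i)\xi_i$ is Lipschitz with a constant $L=L(d)$.
The points
$$
a_p=(L+1)p/B+W(p/B)\in\R^d\qquad(p\in X)
$$
thus satisfy
\begin{equation}\label{sep}
|p-p'|/B\leq|a_p-a_{p'}|\leq C|p-p'|/B.
\end{equation}
Let $X_i$ be the set of $p\in X$ with $p/B\in i+[0,1)^d$. For $p\in X_i$, the point $a_p$ depends only on the $\xi_k$ with $\Vert k-i\Vert_\infty\leq1$.
It is uniformly distributed modulo $\Z^d$, since the coefficient of $\xi_i$ is $1$.

We fix a smooth probability density $\psi$ supported in the unit ball, and define functions on $\T^d$ by
$$
h_p(z)=\Lambda^{-d}\sum_{k\in\Z^d}\psi(B(z-a_p-k)),\qquad h=\sum_{p\in X}h_p.
$$
Then $\int_{\T^d}h_p=\mathbb Eh_p(z)=n^{-d}$. By \eqref{sep}, the points $a_p$ with $p\in X_i$ are $1/B$-separated and form a set of diameter at most $C$.
Hence, $\sum_{p\in X_i}h_p(z)\leq C\Lambda^{-d}$ for all $z$. These sums are independent when $i$ runs through one residue class modulo $3$.
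Applying Bernstein's inequality in each of the $3^d$ classes, we have
$$
\mathbb P(|h(z)-1|>\varepsilon/2)\leq C\exp(-c\varepsilon^2\Lambda^d)=Cn^{-cC_0/16},
$$
where $C$ and $c$ are independent of $C_0$. The function $h$ is $Cn^{d+1}$-Lipschitz, so it suffices to control it at $Cn^{d(d+2)}$ fixed points.
For $C_0$ large, there is therefore an outcome with $\Vert h-1\Vert_\infty\leq\varepsilon$. We fix this outcome.

Next, we remove the error by the ordinary heat flow. Let $u=e^{t\Delta}h\geq1/2$, and let $Y_t$ be the flow of $v=-\nabla u/u$ with $Y_0={\rm id}$.
By \eqref{gauss} applied to $h-1$,
$$
|v|\leq C\varepsilon t^{-1/2},\qquad |Dv|\leq C\varepsilon/t\qquad(0<t\leq1),
$$
and both quantities are at most $C\varepsilon e^{-t}$ for $t\geq1$ by the Fourier expansion of $u$.
Thus, $Y_t$ converges uniformly to a map $Y$, which pushes $h\,dz$ forward to the Lebesgue measure as in Proposition \ref{flow}.
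We write $Y=Y'\circ Y_{B^{-2}}$, where $Y'$ is the flow from time $B^{-2}$ to $\infty$.
The map $Y_{B^{-2}}$ moves each point by at most $C/B$, and the Lipschitz constant of $Y'$ is at most
$\exp(C\varepsilon(1+\log B))\leq C$.

Finally, let $\Pi:\T^d\to[0,n]^d$ be the folding map with coordinates $2n\dist(z_j,\Z)$. It is $2n$-Lipschitz and preserves the normalized Lebesgue measure.
The images $\nu_p$ of the probability measures $n^dh_p\,dz$ under $\Pi\circ Y$ add up to the Lebesgue measure on $[0,n]^d$.
Each $\nu_p$ is supported within distance $Cn/B=C\Lambda$ of $b_p=\Pi(Y'(a_p))$.
The marriage theorem for the matrix $\nu_p(q-[0,1]^d)$, $q\in\{1,\dots,n\}^d$, gives a bijection $f$ with $|f(p)-b_p|\leq C\Lambda$.
By \eqref{sep}, $|b_p-b_{p'}|\leq C\Lambda|p-p'|$. Since $|p-p'|\geq1$ for $p\neq p'$, the map $f$ is $C\Lambda$-Lipschitz.
\end{proof}

\begin{remark}
By the result of \cite{DK} quoted in Section 1, Theorem \ref{nets} is false for small $\alpha>0$, and hence so is Theorem \ref{global}.
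We do not know the least possible exponents, either in these theorems or in Theorem \ref{feige}.
Our solutions satisfy the Jacobian equation in the sense of \eqref{jac}; no Sobolev regularity is asserted.
\end{remark}

\end{document}
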